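# A short proof of the Plancherel theorem for reductive symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Plancherel theorem of Delorme and van den Ban–Schlichtkrull, with its Fourier transform, Plancherel measure and multiplicities, for all groups of Harish-Chandra's class. The Schrödinger group of the Casimir operator embeds the induced representations in $L^2(G/H)$. An integration by parts and Fatou's lemma show that nothing else occurs.

## 1. Introduction

Let $G$ be a real reductive group of Harish-Chandra's class, $H$ an open subgroup of the fixed group of an involution $\sigma$, and $X=G/H$. The Plancherel theorem decomposes $L^2(X)$ into representations induced from discrete series of smaller symmetric spaces. The group case is due to Harish-Chandra [HC]. I know three proofs for symmetric spaces.

- Delorme [D], building on [Ca, CD], uses meromorphic families of $H$-fixed distribution vectors and truncation.
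- Van den Ban and Schlichtkrull obtain a Plancherel formula for spherical functions by a residue calculus [BS1]. They deduce the representation-theoretic theorem from it [BS2, Theorem 10.9].
- Delorme, Knop, Krötz and Schlichtkrull [DKKS, §15] give the quickest known derivation, for algebraic $X$. It rests on their Bernstein decomposition for real spherical spaces. That needs constant term estimates uniform in the representation [DKS], which in turn need a spectral gap for discrete series.

**What is new** is the proof. It uses neither the spherical Plancherel formula of [BS1] nor any result of [BS2] or [DKKS]. It needs no meromorphic continuation, intertwining integrals, residues, or estimates uniform in the spectral parameter. The Eisenstein integrals and their Maass–Selberg relations come out of the argument. There are three steps.

1. Cook's method gives equivariant isometries into $L^2(X)$ with orthogonal ranges (§4).
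2. Conservation of flux shows that an eigenfunction with no singular frequencies is determined by its outgoing wave (§5).
3. Fatou's lemma excludes singular frequencies almost everywhere. The first two steps then show that the ranges fill $L^2(X)$ (§6).

Uniform estimates are unnecessary because step 1 gives a limit in $L^2$, the asymptotics of each single eigenfunction give a pointwise limit, and two such limits agree.

The method of step 1 is Cook's [Co]. Time-dependent scattering was applied to $G/K$ by Semenov-Tian-Shansky [ST]. The flux argument adapts Harish-Chandra's proof of the Maass–Selberg relations. Comparison with boundary degenerations, and averaging over translations, follow Bernstein and Sakellaridis–Venkatesh [SV].

## 2. The theorem

### Geometry

For the structure theory see [HS, Part II]. Fix a Cartan involution $\theta$ commuting with $\sigma$, and write $K=G^\theta$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak h\oplus\mathfrak q$. Fix a compatible invariant form, with Casimir element $\Delta$. The centre of $U(\mathfrak g)$ is $\mathfrak Z(\mathfrak g)$. All actions on functions are left regular.

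Let $\mathfrak a\cong\mathfrak a^*$ be maximal abelian in $\mathfrak p\cap\mathfrak q$, with Weyl group $W$, positive chamber $\mathfrak a^+$ and half sum $\rho$. Elements of $\overline{\mathfrak a^+}$ are *dominant*.

The facets of the root system of $\mathfrak a$ correspond to the $\sigma\theta$-stable parabolic subgroups $Q=L_QN_Q$ containing $\exp\mathfrak a$. These are the only parabolics we use. Write $\mathfrak a_Q^+$ for the facet, $\mathfrak a_Q$ for its span, and $\mathfrak a_Q^{\rm reg}$ for the subset of $\mathfrak a_Q$ where no root of $\mathfrak n_Q$ vanishes. Call $Q$ *standard* if its facet is dominant. Let $M_Q$ be the Langlands factor, $K_Q=K\cap L_Q$, $W_Q$ the Weyl group of $L_Q$, and $\rho_Q$ the half sum for $\mathfrak n_Q$.

Put $\mathcal V=N_K(\mathfrak a)H/H$. Every point of $X$ is $ke^xv$ with $k\in K$, $v\in\mathcal V$ and $x$ dominant. The point determines $\operatorname{Ad}(k)x$, and hence its *polar coordinate* $x$. For $y=gH$ put $\sigma_y=\operatorname{Ad}(g)\sigma\operatorname{Ad}(g)^{-1}$. We normalize the invariant measure by

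$$\int_X f=\sum_{v\in W/W_{K\cap H}}\int_K\int_{\mathfrak a^+}f(ke^xv)\,e^{2\rho(x)}\prod_{\alpha>0}\det\big(1-e^{-2\alpha(x)}\theta\sigma_v\,\big|\,\mathfrak g_\alpha\big)\,dx\,dk, \tag{1}$$

where $dx$ is Euclidean measure and $\int_Kdk=1$.

The set $X_Q=M_Q\mathcal V$ is the disjoint union of the symmetric spaces $M_Q/M_Q\cap vHv^{-1}$, for $v\in W_Q\backslash W/W_{K\cap H}$. Moreover $L_Q\mathcal V=X_Q\times\mathfrak a_Q$. Statements about $X$, including (1), apply componentwise to these spaces. Letting $N_Q$ act trivially on $L_Q\mathcal V$, define

$$Z_Q=K\times_{K_Q}X_Q,\qquad Y_Q=G\times_Q L_Q\mathcal V=K\times_{K_Q}L_Q\mathcal V=Z_Q\times\mathfrak a_Q .$$

In coordinates $(z,b)$, the invariant measure on $Y_Q$ is $e^{2\rho_Q(b)}dz\,db$. Points of $Y_Q$ are $[k,e^xv]$, with polar coordinate $x$ dominant for $L_Q$. Let $d\lambda$ be $(2\pi)^{-\dim\mathfrak a_Q}$ times Euclidean measure on $\mathfrak a_Q$.

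### Representations

Let $\xi$ run over the discrete series of $X_Q$. Put $\bar V(Q,\xi)=\operatorname{Hom}_{M_Q}(\xi,L^2(X_Q))$ and

$$\mathcal H_Q=\widehat{\bigoplus_\xi}\ \bar V(Q,\xi)\otimes\operatorname{Ind}_{K_Q}^K\xi\ \subset L^2(Z_Q).$$

Let $\mathcal H_Q^0$ be the space of $K$-finite vectors in the algebraic sum. Equivalently, it consists of the $K$-finite $\psi\in L^2(Z_Q)$ for which every $\psi[k,\cdot]$ is $\mathfrak Z(\mathfrak m_Q)$-finite.

For $\lambda\in\mathfrak a_Q$, the action of $G$ on the functions $e^{\langle i\lambda-\rho_Q,b\rangle}\psi(z)$ on $Y_Q$ defines a unitary representation on $\mathcal H_Q$:

$$\pi_{Q,\lambda}=\widehat{\bigoplus_\xi}\ 1_{\bar V(Q,\xi)}\otimes\operatorname{Ind}_Q^G(\xi\otimes e^{-i\lambda}).$$

### Eigenfunctions

Let $\mathcal A(X)$ be the space of smooth, $K$-finite, $\mathfrak Z(\mathfrak g)$-finite functions that are *tempered*. This means that for each $D\in U(\mathfrak g)$ there are $C,N$ with
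$$|Df(ke^xv)|\le C(1+|x|)^Ne^{-\rho(x)}\qquad(x\text{ dominant}).$$
Such an $f$ has a *constant term* on $Y_Q$, constructed in Lemma 2. It is a finite sum

$$f_Q(z,b)=\sum_{\mu\in\mathfrak a_Q}e^{\langle i\mu-\rho_Q,b\rangle}p_{Q,\mu}(z,b), \tag{2}$$

with $p_{Q,\mu}$ polynomial in $b$. The $\mu$ that occur are its *frequencies*.

Take a $\theta$-stable Cartan subalgebra $\mathfrak j\supset\mathfrak a$, and put $\mathfrak j_{\mathbb R}=i(\mathfrak j\cap\mathfrak k)+(\mathfrak j\cap\mathfrak p)$. An infinitesimal character of $\mathfrak l_Q$ has *momentum* $\lambda\in\mathfrak a$ if it has a Harish-Chandra parameter in $-i\lambda+\mathfrak j_{\mathbb R}$. This determines $\lambda$ exactly up to $W_Q$, as one sees from compatible positive systems for $\mathfrak a$ and $\mathfrak j$.

Let $d(\lambda)$ be the dimension of the facet containing $\lambda$. Define $\mathcal A_\lambda$ as the span of the $\mathfrak Z(\mathfrak g)$-eigenfunctions $f\in\mathcal A(X)$ of momentum $\lambda$ such that $f_P=0$ whenever $\dim\mathfrak a_P>d(\lambda)$. It depends only on $W\lambda$. For $f\in\mathcal A_\lambda$ and $\lambda\in\mathfrak a_Q^{\rm reg}$, put
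$$c_{Q,\lambda}f=p_{Q,\lambda}.$$

Finally, let $\mathbf P$ contain one $Q$ for each $W$-conjugacy class of spaces $\mathfrak a_Q$. Let $\Omega_Q$ be any open and closed fundamental domain in $\mathfrak a_Q^{\rm reg}$ for $W(\mathfrak a_Q)=N_W(\mathfrak a_Q)/W_Q$.

**Theorem.**

**(a)** *For every $Q$ and almost every $\lambda\in\mathfrak a_Q$, the map $c_{Q,\lambda}$ is a $(\mathfrak g,K)$-isomorphism from $\mathcal A_\lambda$ onto $(\pi_{Q,\lambda},\mathcal H_Q^0)$. Its inverse $E_{Q,\lambda}$ is the normalized Eisenstein integral.*

**(b)** *For $f\in C_c^\infty(X)$, the formula $\langle\mathcal F_Qf(\lambda),\psi\rangle=\int_Xf\,\overline{E_{Q,\lambda}\psi}$ defines $\mathcal F_Qf(\lambda)\in\mathcal H_Q$ for almost every $\lambda$. The transform $(\mathcal F_Q)_Q$ extends to a unitary $G$-isomorphism*

$$L^2(X)\ \cong\ \bigoplus_{Q\in\mathbf P}\ \widehat{\bigoplus_\xi}\int_{\Omega_Q}^\oplus \bar V(Q,\xi)\otimes\operatorname{Ind}_Q^G(\xi\otimes e^{-i\lambda})\,d\lambda .$$

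**(c)** *The induced representations in (b) are irreducible and pairwise inequivalent. So their multiplicities are $\dim\bar V(Q,\xi)$.*

**(d)** *The image of $(\mathcal F_Q)_Q$ in $\bigoplus_{Q\in\mathbf P}L^2(\mathfrak a_Q,\mathcal H_Q)$ consists of the families with $\varphi_Q(s\lambda)=c_{Q,s\lambda}E_{Q,\lambda}\,\varphi_Q(\lambda)$ for $s\in W(\mathfrak a_Q)$. Here $c_{Q,s\lambda}E_{Q,\lambda}$ extends to a unitary intertwining operator.*

This contains Theorems 10.9 and 10.11 of [BS2]; §7 matches the notation.

### What is assumed

We use basic representation theory as in [Kn] and three classical results. The first and third are also inputs to [BS1, BS2]. The second is a general fact about homogeneous spaces of polynomial growth.

**(F1)** Discrete series of a reductive symmetric space have finite multiplicity [Ba, Theorem 3.1] and real infinitesimal character [OM]. (In [OM] reality is stated for the parameter of the invariant differential operators. The infinitesimal character differs from it by a sign and a real $\rho$-shift.) In particular $\mathcal H_Q^0$ has countable dimension.

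**(F2)** (Gelfand–Kostyuchenko, Bernstein [Be].) Let $\mathcal C(X)$ be the space of smooth $f$ with $(1+|x|)^NDf\in L^2(X)$ for all $N$ and $D$. Let $\Phi:L^2(X)\to\int^\oplus\mathcal H_s\,ds$ be a bounded $G$-map to a direct integral of unitary representations. Then there are continuous $G$-maps $\Phi_s:\mathcal C(X)\to\mathcal H_s$ such that, for each $f\in\mathcal C(X)$, we have $(\Phi f)(s)=\Phi_sf$ almost everywhere.

**(F3)** (Bruhat, Harish-Chandra; [KV, Theorem 4.11].) If $\xi$ is irreducible and unitary with real infinitesimal character, and $\lambda\in\mathfrak a_Q^{\rm reg}$, then $\operatorname{Ind}_Q^G(\xi\otimes e^{-i\lambda})$ is irreducible.

We also recall that a $K$-finite, $\mathfrak Z(\mathfrak g)$-finite distribution $f$ that is continuous on $\mathcal C(X)$ lies in $\mathcal A(X)$. Indeed, $Df=\phi*f$ for some $\phi\in C_c^\infty(G)$. By (1), a fixed ball in $G$ sweeps out a volume at least $ce^{2\rho(x)}$ around $ke^xv$. So $Df(ke^xv)$ is the value of $f$ on a test function whose seminorms are $O((1+|x|)^Ne^{-\rho(x)})$.

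Thus, in (F2), the adjoint $\Phi_s^*$ maps $K$-finite, $\mathfrak Z(\mathfrak g)$-finite vectors equivariantly into $\mathcal A(X)$.

## 3. The space near infinity

Fix $Q$, which we may take to be standard. Define $\iota:Y_Q\to X$ by $\iota[k,m]=km$ for $k\in K$ and $m\in L_Q\mathcal V$. Put $S_m=\theta\sigma_m|_{\mathfrak n_Q}$. Then

$$S_{lm}=\operatorname{Ad}(\theta l)S_m\operatorname{Ad}(l)^{-1}\quad(l\in L_Q),\qquad S_{e^xv}=e^{-2\alpha(x)}\theta\sigma_v\ \text{ on }\mathfrak g_\alpha .$$

The difference between $X$ and $Y_Q$ is measured by

$$w[k,m]=\min(1,\|S_m\|)=\min\Big(1,\max_{\mathfrak g_\alpha\subset\mathfrak n_Q}e^{-2\alpha(x)}\Big),$$

with $w=0$ if $Q=G$.

For $\zeta\in\mathfrak n_Q$, the element $\zeta+\sigma_m\zeta=(1-S_m)\zeta+(1+\theta)S_m\zeta$ lies in the isotropy algebra of $m\in X$. Hence, where $w<1$,

$$\zeta\equiv-(1+\theta)S_m(1-S_m)^{-1}\zeta\ \in\mathfrak k\quad\text{modulo that isotropy algebra.} \tag{3}$$

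Since $\mathfrak g=\mathfrak k+\mathfrak l_Q+\mathfrak n_Q$, the map $\iota$ is a submersion on $\{w<1\}$. It is injective there, because $x$ is dominant and its centralizer in $K$ lies in $K_Q$. So it is an open embedding on this set. By (1), its Jacobian is $\det(1-S_m)$.

Let $\chi=\chi_0(\operatorname{tr}S_m^*S_m)$, where $\chi_0\in C_c^\infty(-\frac14,\frac14)$ is real and equals $1$ near $0$. For a function $u$ on $Y_Q$, transport $\chi u$ to $X$ by $\iota$, extend it by zero, and call the result $ju$. The map $j$ is $K$-equivariant and bounded on $L^2$.

**Lemma 1.** *We have $\big|\|ju\|^2-\|u\|^2\big|\le C\|wu\|\|u\|$. For each $D\in U(\mathfrak g)$ there are finitely many $D_i\in U(\mathfrak g)$ such that, for smooth $u$,*
$$|Dju-jDu|\circ\iota\le w\sum_i|D_iu|\quad\text{on }\{w<1\}.$$

*Proof.* The first claim holds because $\chi^2\det(1-S_m)=1+O(w)$.

For the second, work on $K\times L_Q\mathcal V$. Let $\mathcal I$ consist of the functions $\varphi(k,S_m)$, with $\varphi$ smooth on $K\times\{\|S\|<1\}$ and $\varphi(k,0)=0$. For $\zeta\in\mathfrak g$, split $\operatorname{Ad}(k)^{-1}\zeta$ along $\mathfrak k\oplus(\mathfrak l_Q\cap\mathfrak p)\oplus\mathfrak n_Q$. The first two parts act in the same way on $X$ and on $Y_Q$, and they preserve $\mathcal I$ by the rule for $S_{lm}$. The third part acts by zero on $Y_Q$ and by (3) on $X$.

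So the two actions of $\zeta$ differ by an element of $\mathcal I\cdot\mathfrak k$. Since $\chi-1\in\mathcal I$, Leibniz' rule gives $(Dju-jDu)\circ\iota=\sum\varphi_iD_iu$, with $\varphi_i\in\mathcal I$ supported in $\|S\|\le\frac12$. Such $\varphi_i$ are $O(w)$. ∎

We shall use the following elementary fact. Let $F(b)=\sum e^{i\langle\mu,b\rangle}q_\mu(b)$ be a finite sum with polynomial coefficients. Let $B$ be a closed ball in $\mathfrak a_Q^+$, with normalized measure. Then

$$\lim_{n\to\infty}\int_B|F(nb)|^2\,db\ \ge\ \sup_{\mu,b}|q_\mu(b)|^2 . \tag{4}$$

Indeed, apply the Riemann–Lebesgue lemma to the terms of top degree. The limit is $\sum|q_\mu|^2$ if all $q_\mu$ are constant, and is infinite otherwise.

The next lemma is due to Harish-Chandra and Carmona [Ca]; see also [DKS]. We need it only for one function at a time, where the proof is short.

**Lemma 2.** *For $f\in\mathcal A(X)$ there is a unique $f_Q$ of the form (2) such that, for some $C,N$ and $\epsilon>0$, and all dominant $x$,*

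$$|f\circ\iota-f_Q|\,[k,e^xv]\le C(1+|x|)^Ne^{-\rho(x)}w^\epsilon. \tag{5}$$

1. *The map $f\mapsto f_Q$ is a $(\mathfrak g,K)$-map. It is compatible with conjugation of $Q$ by $N_K(\mathfrak a)$.*
2. *The functions $f_Q^k=e^{\rho_Q}f_Q[k,\cdot]$ lie in $\mathcal A(L_Q\mathcal V)$. For $P\subset Q$, we have $(f_Q^k)_{P\cap L_Q}[k',m]=e^{\rho_Q}f_P[kk',m]$.*
3. *Suppose $\mathfrak a_G=0$. Then $f\in L^2(X)$ if and only if $f_Q=0$ for all $Q\ne G$. In that case $e^{\epsilon|x|}f\in L^2(X)$ for some $\epsilon>0$.*

*Proof.* For $Q=G$ take $f_Q=f$. Otherwise let $V$ be the $(\mathfrak g,K)$-module generated by $f$. Since $\mathfrak Z(\mathfrak l_Q)$ is finite over $\mathfrak Z(\mathfrak g)$, a cofinite ideal of $\mathfrak Z(\mathfrak l_Q)$ annihilates $V/\mathfrak n_QV$. Fix $b\in\mathfrak a_Q^+$. For $h\in V$ and $m\in L_Q\mathcal V$, put $F(t)=e^{t\rho(b)}h(e^{tb}m)$. There is then a fixed monic polynomial $p$ with

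$$p(d/dt)F(t)=e^{t\rho(b)}h'(e^{tb}m),$$

where $h'\in\mathfrak n_QV$ does not depend on $m$.

Suppose $m$ has dominant polar coordinate $x$, and put $a=(1+|x|)^Ne^{-\rho(x)}$ with $N$ large. For $t\ge0$, the derivatives of $F$ up to order $\deg p$ are $O(a(1+t)^N)$. By (3), $p(d/dt)F=O(ae^{-\delta t})$ for some $\delta>0$. Variation of constants gives

$$F(t)=F_0(t)+O(ae^{-\epsilon t}),$$

for a unique exponential polynomial $F_0$ with imaginary exponents. Its coefficients are $O(a)$.

Any $m$ becomes dominant after translation along $b$, locally uniformly. So we may define $h_Q[e,m]=F_0(0)$ for all $m$, and then $F_0(t)=e^{t\rho(b)}h_Q[e,e^{tb}m]$. The variation of constants formula can be differentiated in $m$. Hence $h\mapsto h_Q[e,\cdot]$ is an $(\mathfrak l_Q,K_Q)$-map. It kills $\mathfrak n_QV$, by (3). Therefore $h_Q[k,m]=(k^{-1}h)_Q[e,m]$ defines a $(\mathfrak g,K)$-map, and each $f_Q^k$ is $\mathfrak Z(\mathfrak l_Q)$-finite.

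Now let $x$ be dominant for $L_Q$. Write $x=x'+tb$, where $t$ is the minimum of $\alpha(x)/\alpha(b)$ over the roots of $\mathfrak n_Q$. Then $x'$ is dominant and $|t|\le C|x|$. The bound on $F_0$ at $x'$ shows that $f_Q^k$ is tempered, which forces the form (2). If $x$ is dominant, then $t\ge0$ and $w\ge e^{-Ct}$, so the bound on $F-F_0$ gives (5).

An exponential polynomial with imaginary exponents that tends to zero as $t\to+\infty$ vanishes. Applying this to (5) along rays in $\mathfrak a_Q^+$ gives uniqueness and compatibility with conjugation. Applying it along rays in $\mathfrak a_P^+$ gives the formula in 2.

For 3, suppose all proper constant terms vanish. For each dominant $x$, some maximal standard $Q$ has $w\le e^{-c|x|}$, so (5) gives exponential decay. Conversely, suppose $f_Q\ne0$ with $Q\neq G$. By (4) and (5), the integral of $|f|^2$ over $\iota(U\times nB)$ is unbounded in $n$, for a suitable compact $U\subset Z_Q$. ∎

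Applying 2 and 3 to $X_P$, and using (F1), gives two consequences.

- **(C1)** Elements of $\mathcal H_P^0$ decay exponentially, in the $L^2$ sense.
- **(C2)** If $f_{P'}=0$ for all $P'\subsetneq P$, then every $p_{P,\mu}(\cdot,b)$ lies in $\mathcal H_P^0$. All infinitesimal characters occurring in the $\mu$-term of $f_P^k$ then have momentum $\mu$.

## 4. Wave operators

Let $Q$ be standard. The Euclidean Fourier transform

$$u(z,b)=\int_{\mathfrak a_Q} e^{\langle i\lambda-\rho_Q,b\rangle}\hat u(\lambda)(z)\,d\lambda$$

identifies $\mathcal K_Q=\int^\oplus_{\mathfrak a_Q^+}\pi_{Q,\lambda}\,d\lambda$ with a closed invariant subspace of $L^2(Y_Q)$.

Let $\mathcal D_Q$ be the space of $u$ with $\hat u\in C_c^\infty(\mathfrak a_Q)\otimes\mathcal H_Q^0$. Let $\mathcal D_Q^+$ be the subspace with $\operatorname{supp}\hat u\subset\mathfrak a_Q^+$. It is $U(\mathfrak g)$-stable and dense in $\mathcal K_Q$. Let $T_b$ be translation by $b\in\mathfrak a_Q$, which multiplies $\hat u$ by $e^{-i\langle\lambda,b\rangle}$.

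In any unitary representation, $\Delta$ is essentially self-adjoint on the smooth vectors, and $e^{it\Delta}$ commutes with $G$. On the $\xi$-summand of $\pi_{Q,\lambda}$, the operator $\Delta$ is a real constant minus $|\lambda|^2$.

**Proposition 3.** *The limit $\mathcal J_Qu=\lim_{t\to+\infty}e^{-it\Delta}je^{it\Delta}u$ exists for $u\in\mathcal K_Q$. It defines a $G$-equivariant isometry $\mathcal K_Q\to L^2(X)$. The ranges for distinct standard $Q$ are orthogonal. For $u\in\mathcal D_Q^+$ and $b\in\mathfrak a_Q^+$,*

$$\|\mathcal J_QT_{nb}u-jT_{nb}u\|\to0\qquad(n\to\infty). \tag{6}$$

*Proof.* Let $u\in\mathcal D_Q^+$, $t,n\ge0$ and $\delta>0$. Outside the region

$$\operatorname{dist}\big(x,\ nb+2t\operatorname{supp}\hat u\big)\le\delta(t+n), \tag{7}$$

the function $e^{it\Delta}T_{nb}u$ has norm $O((t+n)^{-N})$ for every $N$. In the $Z_Q$ variable this is (C1). In the variable $b'\in\mathfrak a_Q$ it follows by integration by parts, since the phase $\langle\lambda,b'-nb\rangle-t|\lambda|^2$ has gradient $b'-nb-2t\lambda$.

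Both $b$ and the compact set $\operatorname{supp}\hat u$ lie in $\mathfrak a_Q^+$. So for small $\delta$ we have $w\le e^{-c(t+n)}$ on the region (7). Hence

$$\|w\,e^{it\Delta}T_{nb}u\|\le C(1+t+n)^{-2}. \tag{8}$$

By density, $we^{it\Delta}\to0$ strongly on $\mathcal K_Q$.

*Existence.* The $t$-derivative of $e^{-it\Delta}je^{it\Delta}T_{nb}u$ has norm $\|(\Delta j-j\Delta)e^{it\Delta}T_{nb}u\|$. This is $O((1+t+n)^{-2})$, by Lemma 1 and by (8) for the vectors $D_iu$. Integrating over $t\ge0$ gives the limit on $\mathcal D_Q^+$, and also (6). The limit extends to $\mathcal K_Q$ by density. It is an isometry by the first claim of Lemma 1.

*Equivariance.* The map $j$ commutes with $K$, and by Lemma 1 it preserves smooth vectors. For $\zeta\in\mathfrak g$ and $u\in\mathcal D_Q^+$,

$$\|(e^\zeta j-je^\zeta)e^{it\Delta}u\|\le C\sum_i\int_0^1\|w\,e^{it\Delta}D_ie^{r\zeta}u\|\,dr .$$

The right side tends to $0$ by dominated convergence. Since $G=K\exp\mathfrak p$, the map $\mathcal J_Q$ is equivariant.

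*Orthogonality.* By (7), $je^{it\Delta}u$ concentrates where $x/2t$ is close to $\operatorname{supp}\hat u\subset\mathfrak a_Q^+$. Distinct facets are disjoint. ∎

## 5. Conservation of flux

**Lemma 4.** *Suppose $\mathfrak a_G=0$. Let $f\in\mathcal A(X)$ be an eigenfunction of $\Delta$ with real eigenvalue. Suppose that, for each maximal standard $Q$, every $p_{Q,\mu}$ is independent of $b$ and lies in $\mathcal H_Q^0$. Let $e_Q$ be the unit vector in $\mathfrak a_Q^+$. Then, summing over these $Q$,*

$$\sum_{Q}\sum_\mu\langle\mu,e_Q\rangle\,\|p_{Q,\mu}\|^2=0 .$$

*Proof.* Put $\eta=\chi_0(|x|/T)\in C_c^\infty(X)$. Then $\operatorname{Im}\langle\Delta f,\eta f\rangle=0$. The function $\eta$ is $K$-invariant. At $ke^xv$, the derivative of $|x|$ along the flow of $\zeta\in\mathfrak p$ is $\langle\zeta,\operatorname{Ad}(k)x\rangle/|x|$. So one integration by parts gives

$$\operatorname{Im}\ \frac1T\int_X\chi_0'(|x|/T)\,(\partial f)\,\bar f=0,$$

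where $\partial$ is the derivative along the flow of $\operatorname{Ad}(k)x/|x|$.

Divide $\mathfrak a^+$ into cones $\Gamma_Q$, according to which simple root is largest. On $\Gamma_Q$ we have $w\le e^{-c|x|}$. Apply (5) to $f$ and its first derivatives. On $\Gamma_Q$ we may then replace $f$ by $f_Q$, and the measure by that of $Y_Q$, with total error $O(1/T)$.

Use the coordinates $(z,Tre_Q)$ on $Y_Q$. The integrand is dominated by a fixed integrable function of $(z,r)$. This is because $r$ stays in a bounded interval, and $f_Q$ and its derivatives have coefficients in $L^2(Z_Q)$. For fixed $z$ and $r>0$, as $T\to\infty$, the polar coordinate enters $\Gamma_Q$, while $|x|/T\to r$ and $x/|x|\to e_Q$. So the contribution of $\Gamma_Q$ is

$$\operatorname{Im}\sum_{\mu,\mu'}i\langle\mu,e_Q\rangle\langle p_{Q,\mu},p_{Q,\mu'}\rangle\int_0^\infty\chi_0'(r)\,e^{iTr\langle\mu-\mu',e_Q\rangle}\,dr+o(1).$$

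By the Riemann–Lebesgue lemma, this tends to $-\sum_\mu\langle\mu,e_Q\rangle\|p_{Q,\mu}\|^2$. ∎

**Proposition 5.** *If $\lambda\in\mathfrak a_Q^{\rm reg}$, then $c_{Q,\lambda}$ is an injective $(\mathfrak g,K)$-map $\mathcal A_\lambda\to(\pi_{Q,\lambda},\mathcal H_Q^0)$. For $f\in\mathcal A_\lambda$, the norm $\|c_{P,\mu}f\|$ is the same for all pairs $(P,\mu)$ with $\mu\in W\lambda\cap\mathfrak a_P^{\rm reg}$.*

*Proof.* Distinct infinitesimal characters are orthogonal in $\pi_{Q,\lambda}$. So it suffices to treat an eigenfunction $f\ne0$.

*There are no polynomial factors.* For $R\supset Q$, let $g^k$ be the sum of the generalized $\mathfrak Z(\mathfrak l_R)$-eigencomponents of $f_R^k$ of momentum $\lambda$. An element of $W(\mathfrak g,\mathfrak j)$ fixing a point of $-i\lambda+\mathfrak j_{\mathbb R}$ fixes $\lambda$. It therefore lies in $W(\mathfrak l_Q,\mathfrak j)\subset W(\mathfrak l_R,\mathfrak j)$. Hence
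$$\mathfrak j_{\mathbb C}/W(\mathfrak l_R,\mathfrak j)\to\mathfrak j_{\mathbb C}/W(\mathfrak g,\mathfrak j)$$
is a local isomorphism at such a point. Since $\mathfrak Z(\mathfrak g)$ acts on $f$ by scalars, the components of $g^k$ are true eigenfunctions of $\mathfrak Z(\mathfrak l_R)$. Thus $g^k=e^{i\langle\lambda,b\rangle}h^k$ for $b\in\mathfrak a_R$, with $h^k\in\mathcal A(X_R)$.

For $R=Q$, this and (C2) show that $c_{Q,\lambda}f\in\mathcal H_Q^0$. Equivariance follows from Lemma 2.

*Some coefficient is nonzero.* Take $P$ minimal with $f_P\ne0$, and let $\mu$ be a frequency of $f_P$. By (C2), $\mu\in W\lambda$. Since $\dim\mathfrak a_P\le d(\lambda)=d(\mu)$, we have $\mu\in\mathfrak a_P^{\rm reg}$. So $c_{P,\mu}f\neq0$. As $\pi_{P,\mu}$ is unitary, the Casimir eigenvalue of $f$ is real. Injectivity will now follow from the equality of norms.

*The norms are equal.* The norm $\|c_{P,\mu}f\|$ is constant on $W$-orbits of pairs. So it suffices to compare $(Q,\lambda)$ and $(Q',\lambda)$ when $\mathfrak a_Q^+$ and $\mathfrak a_{Q'}^+$ are adjacent chambers of $\mathfrak a_Q$. Let $\mathfrak a_R^+$ be their common face of codimension one, and form $h^k$ as above.

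The Harish-Chandra image of $\Delta$ is $\Delta_{\mathfrak l_R}-|\rho_R|^2$. So $h^k$ is an eigenfunction of the Casimir of $M_R$, with real eigenvalue. The maximal parabolics of $M_R$ come from the $P\subset R$ with $\dim\mathfrak a_P=d(\lambda)$. By Lemma 2 and (C2), the constant term of $h^k$ along $P\cap M_R$ has coefficients
$$[k',m]\mapsto(c_{P,\mu}f)[kk',m],\qquad \mu\in W_R\lambda\cap\mathfrak a_P .$$

These pairs $(P,\mu)$ form exactly two $W_R$-orbits, those of $(Q,\lambda)$ and $(Q',\lambda)$. Indeed, conjugating $\mu$ to $\lambda$ carries $\mathfrak a_P^+$ to a chamber of $\mathfrak a_Q$ with face $\mathfrak a_R^+$. The two orbits are distinct because the stabilizer $W_Q$ of $\lambda$ fixes $Q$. Each orbit contains exactly one pair with $P\cap M_R$ standard in $M_R$.

Let $e\in\mathfrak a_Q$ be the unit normal to $\mathfrak a_R$ pointing towards $\mathfrak a_Q^+$. Apply Lemma 4 to $h^k$, sum over the components of $X_R$, and integrate over $k\in K$. The result is

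$$\langle\lambda,e\rangle\big(\|c_{Q,\lambda}f\|^2-\|c_{Q',\lambda}f\|^2\big)=0 .$$

Since $\lambda$ is regular, $\langle\lambda,e\rangle\ne0$. ∎

## 6. Completeness

**Lemma 6.** *Let $A:L^2(X)\to L^2(S,ds)$ be bounded, where $S$ is a $\sigma$-finite measure space. Suppose there are $\mathfrak Z(\mathfrak g)$-eigenfunctions $f_s\in\mathcal A(X)$ such that, for each $h\in\mathcal C(X)$, we have $Ah(s)=\langle h,f_s\rangle$ almost everywhere.*

1. *For almost every $s$, we have $f_s\in\mathcal A_{\lambda(s)}$ for some dominant $\lambda(s)$.*
2. *For standard $Q$ and $u\in\mathcal D_Q^+$, there is a sequence $b_n\in\mathfrak a_Q$ such that, for almost every $s$ with $\lambda(s)\in\mathfrak a_Q^+$,*

$$e^{i\langle\lambda(s),b_n\rangle}\,(A\mathcal J_QT_{b_n}u)(s)\ \longrightarrow\ \big\langle\hat u(\lambda(s)),\,c_{Q,\lambda(s)}f_s\big\rangle . \tag{9}$$

*Proof.* Let $Q$ be standard, $u\in\mathcal D_Q$ and $f\in\mathcal A(X)$. Then $ju\in\mathcal C(X)$, by Lemma 1 and (C1). By Lemma 2,
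$$\chi\det(1-S_m)\,f\circ\iota-f_Q=O\big((1+|x|)^Ne^{-\rho(x)}w^\epsilon\big)$$
on all of $Y_Q$. The function $T_{nb}u$ decreases rapidly away from $x=nb$, and $w$ is exponentially small within distance $\delta n$ of that point. So Cauchy–Schwarz gives, uniformly for $b\in B$,

$$\langle jT_{nb}u,f\rangle-\langle T_{nb}u,f_Q\rangle\to0 . \tag{10}$$

*Proof of 1.* Put
$$I_u(s)=\liminf_n\int_B|\langle jT_{nb}u,f_s\rangle|^2db.$$
Fatou's lemma gives $\int_S I_u\,ds\le\|Aj\|^2\|u\|^2$.

Fix $\psi\in\mathcal H_Q^0$. The singular set $\mathfrak a_Q\setminus\mathfrak a_Q^{\rm reg}$ has measure zero. So there are $\phi_l\in C_c^\infty(\mathfrak a_Q)$ with $\|\phi_l\|_2\to0$, each equal to $1$ near all singular points of norm at most $l$. Put $\hat u_l=\phi_l\otimes\psi$. By Fatou's lemma again, $\liminf_lI_{u_l}(s)=0$ almost everywhere.

Let $\mu$ be a singular frequency of $(f_s)_Q$. For $l\ge|\mu|$, the coefficient of $e^{-i\langle\mu,b\rangle}$ in the exponential polynomial $b\mapsto\langle T_bu_l,(f_s)_Q\rangle$ is $\langle\psi,p_{Q,\mu}(\cdot,b)\rangle$. By (10) and (4),
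$$I_{u_l}(s)\ge\sup_b|\langle\psi,p_{Q,\mu}(\cdot,b)\rangle|^2 .$$
Let $\psi$ run through a countable basis. Outside one null set of $s$, we obtain $p_{Q,\mu}(\cdot,b)\perp\mathcal H_Q^0$ for all standard $Q$ and all singular $\mu$.

Take such an $s$ with $f_s\ne0$. Choose $Q$ with $(f_s)_Q\neq0$ and $\dim\mathfrak a_Q$ as large as possible. By conjugation we may take $Q$ standard. By (C2), the coefficients of $(f_s)_Q$ lie in $\mathcal H_Q^0$. So any frequency $\mu$ is regular, that is, $d(\mu)=\dim\mathfrak a_Q$. By (C2) again, $f_s$ has momentum $\mu$. Hence $f_s\in\mathcal A_\mu$.

*Proof of 2.* By (6), there is a subsequence $b_n$ of the multiples of some $b\in B$ along which $A\mathcal J_QT_{b_n}u-AjT_{b_n}u\to0$ almost everywhere. Suppose $\lambda=\lambda(s)\in\mathfrak a_Q^+$. By (C2), the frequencies of $(f_s)_Q$ lie in $W\lambda$, and this orbit meets $\mathfrak a_Q^+$ only in $\lambda$. Hence
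$$\langle T_bu,(f_s)_Q\rangle=e^{-i\langle\lambda,b\rangle}\langle\hat u(\lambda),c_{Q,\lambda}f_s\rangle .$$
Now apply (10). ∎

**Proposition 7.** *The map $\bigoplus\mathcal J_Q:\bigoplus_{Q\ \mathrm{standard}}\mathcal K_Q\to L^2(X)$ is unitary. For standard $Q$ and almost every $\lambda\in\mathfrak a_Q^+$, the map $c_{Q,\lambda}$ is bijective. Moreover $\widehat{\mathcal J_Q^*h}=\mathcal F_Qh$ on $\mathfrak a_Q^+$ for $h\in\mathcal C(X)$.*

*Proof.* We apply (9) twice. Each time, $u$ runs through a countable subset of $\mathcal D_Q^+$ whose values $\hat u(\lambda)$ span $\mathcal H_Q^0$ at every $\lambda\in\mathfrak a_Q^+$.

*Surjectivity.* The orthogonal complement $\mathcal R$ of the ranges is $G$-invariant. Decompose it as a direct integral $\int^\oplus\mathcal H_s\,ds$ of irreducible representations, and apply (F2) to the projection $\Phi$ onto $\mathcal R$.

Let $g\in\mathcal R$ be $K$-finite, and put
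$$\psi_s=\frac{g(s)}{1+\|g(s)\|},\qquad f_s=\Phi_s^*\psi_s,\qquad Ah(s)=\langle(\Phi h)(s),\psi_s\rangle .$$
Lemma 6 applies, and $A\mathcal J_Q=0$ for every standard $Q$. Each dominant $\lambda(s)$ lies in some standard facet $\mathfrak a_Q^+$. For that $Q$, (9) gives $c_{Q,\lambda(s)}f_s=0$ almost everywhere. By Proposition 5, $f_s=0$ almost everywhere. So $A=0$, and $Ag=0$ forces $g=0$. Hence $\mathcal R=0$.

*The kernel of the transform.* Apply (F2) to $\Phi=\mathcal J_Q^*$, with $S=\mathfrak a_Q^+$. Let $\psi\in\mathcal H_Q^0$ lie in one $\xi$-summand, and put
$$f_\lambda=\Phi_\lambda^*\psi,\qquad Ah(\lambda)=\langle\widehat{\mathcal J_Q^*h}(\lambda),\psi\rangle .$$
By (F1), the eigenfunction $f_\lambda$ has momentum $\lambda$. So $f_\lambda\in\mathcal A_\lambda$ almost everywhere, by Lemma 6. Since $\mathcal J_Q^*\mathcal J_Q=1$, the left side of (9) equals $\langle\hat u(\lambda),\psi\rangle$. Hence $c_{Q,\lambda}f_\lambda=\psi$ almost everywhere.

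Let $\psi$ run through a countable basis. For almost every $\lambda$, the injective map $c_{Q,\lambda}$ is then onto, with inverse $\Phi_\lambda^*$. This proves the remaining claims. ∎

## 7. Proof of the theorem

**Other chambers.** Let $Q$ be arbitrary and $\lambda\in\mathfrak a_Q^{\rm reg}$. Take $P$ with $\lambda\in\mathfrak a_P^+$. By Proposition 7 and conjugation, $c_{P,\lambda}$ is bijective for almost every such $\lambda$.

Then $c_{Q,\lambda}c_{P,\lambda}^{-1}$ is an injective endomorphism of $\mathcal H_P^0=\mathcal H_Q^0$. It commutes with $K$ and with $\mathfrak Z(\mathfrak g)$, which act identically in $\pi_{P,\lambda}$ and $\pi_{Q,\lambda}$. Their joint isotypic subspaces are finite dimensional, by (F1) and because only finitely many $\xi$ share an infinitesimal character. So $c_{Q,\lambda}$ is onto. This proves the first sentence of (a).

**Parts (b) and (d).** Let $s\in W$ and let $P$ be any parabolic with $s\lambda\in\mathfrak a_P^{\rm reg}$. By Proposition 5, $C(\lambda)=c_{P,s\lambda}E_{Q,\lambda}$ is an isometric $(\mathfrak g,K)$-isomorphism. So it extends to a unitary equivalence $\pi_{Q,\lambda}\cong\pi_{P,s\lambda}$. By the definition of $\mathcal F$,

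$$\mathcal F_Pf(s\lambda)=C(\lambda)\,\mathcal F_Qf(\lambda). \tag{11}$$

The operator $C(\lambda)$ is measurable in $\lambda$. By composition, it suffices to check this for dominant $\lambda\in\mathfrak a_Q^+$. There $E_{Q,\lambda}\psi=\Phi_\lambda^*\psi$ is measurable in $\lambda$, and (5) gives
$$(c_{P,\mu}f)(z)=\lim_n\int_Be^{\langle\rho_P-i\mu,nb\rangle}f(\iota(z,nb))\,db,$$
where $B$ is now a ball in $\mathfrak a_P^+$.

The union of the standard facets meets every $W$-orbit in $\mathfrak a$ exactly once. So does $\bigsqcup_{Q\in\mathbf P}\Omega_Q$, which is also a union of facets. The facets of the two sets are therefore matched by elements of $W$, and these preserve $d\lambda$. Now (11) turns Proposition 7 into (b).

By (11), the image of $(\mathcal F_Q)_Q$ satisfies the relations in (d). A family satisfying them is determined by its restrictions to the $\Omega_Q$. So (d) follows from (b).

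**Part (c).** Irreducibility follows from (F1) and (F3). The momentum of $\pi=\operatorname{Ind}_Q^G(\xi\otimes e^{-i\lambda})$ determines $W\lambda$, and hence $Q\in\mathbf P$ and $\lambda\in\Omega_Q$.

To recover $\xi$, use the induced character formula. Let $l\in L=L_Q$ be regular in $G$, and let $D_G,D_L$ be the Weyl discriminants. Then

$$\big(|D_G|^{1/2}\Theta_\pi\big)(l)=\sum_{gL\in(G/L)^l}\big(|D_L|^{1/2}\Theta_{\xi\otimes e^{-i\lambda}}\big)(g^{-1}lg).$$

Replace $l$ by $le^\zeta$, with $\zeta$ small in the Cartan subalgebra $\mathfrak g^l$. The term of $gL$ is an exponential polynomial in $\zeta$. By (F1), its exponents have imaginary part $-\operatorname{Ad}(g)\lambda$, taken as in the definition of momentum. Since $Z_G(\lambda)=L$, only the term $gL=L$ has imaginary part $-\lambda$. So $\Theta_\pi$ determines $\Theta_{\xi\otimes e^{-i\lambda}}$, and hence $\xi$.

**Identification with the normalized Eisenstein integral.** It remains to match our notation with that of [BS2]. This is the only place where [BS1] is used.

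For $K$-finite $T$ in the $\xi$-summand of $\mathcal H_Q$, put $\psi_T(m)(k)=T[k,m]$. The Fourier transform of [BS2] has kernel
$$J_{Q,\xi,\nu}(T)=E^\circ(Q:\psi_T:\nu)(\cdot)(e).$$
The definition of $E^\circ$ and the description of its constant terms [BS1, §§13–17] say the following for generic $\nu=i\lambda$.

- The function $J_{Q,\xi,\nu}(T)$ is tempered, with the infinitesimal character of $\operatorname{Ind}_Q^G(\xi\otimes e^{-\nu})$.
- Its constant terms vanish along all $P$ with $\dim\mathfrak a_P>\dim\mathfrak a_Q$.
- Its coefficient of $e^{\nu-\rho_Q}$ along $Q$ is $T$.

That is, $J_{Q,\xi,i\lambda}(T)\in\mathcal A_\lambda$ and $c_{Q,\lambda}J_{Q,\xi,i\lambda}(T)=T$. By Proposition 5, $J_{Q,\xi,i\lambda}(T)=E_{Q,\lambda}T$, which completes (a).

Consequently the $\xi$-component of $\mathcal F_Qf(\lambda)$ is the transform $\hat f(Q:\xi:i\lambda)$ of [BS2]. The measure $|W||W_Q|^{-1}d\mu_Q$ of [BS2] is, by its definition, the measure dual to $db$, which is our $d\lambda$. With the parameter $\nu=-i\lambda$, parts (b) and (c) are therefore exactly [BS2, Theorem 10.9]. ∎
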